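\documentclass[aps,pre,onecolumn,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Nbb}{N_{\text{bb}}}
\newcommand{\Hch}{H_s^{\text{ch}}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ud}{\,\text{d}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}

\title{Decay rates and counting function of bouncing-ball modes in stretched billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider billiards made of a rectangle and a narrowing wing, among them the
cosine, the stadium, and the Sinai billiard, under horizontal stretching.
Without a random-wave model, we prove that the decay rate of the bouncing-ball
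mode $(m,n)$, averaged over the stretching, has the exact order $n^2/\sqrt m$
for $n\ll\sqrt m$. This includes the stadium, for which a faster decrease had
been reported. For $n\ll m^{1/4}$ and most stretchings we show that a true
eigenfunction is close to the rectangle mode $(m,n)$. Hence
$\Nbb(E)\geq E^{5/8-o(1)}$ for almost every stretching. In the range
$n\ll\sqrt m$ the exponent $5/8$ is exact if the modes are counted by their decay
rates, or if their eigenvalues must stay within a fixed distance of those of the
rectangle.
\end{abstract}

\maketitle

\section{Introduction}

A quantum billiard describes a particle confined to a planar domain by hard
walls. Its stationary states are the Dirichlet eigenfunctions of the Laplacian.
If the classical motion is ergodic, almost all of them spread uniformly over the
domain \cite{GL,ZZ}. The best known exceptions occur when the domain contains a
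rectangle between two parallel walls. One then observes eigenfunctions which look
like modes of the rectangle, with a large quantum number $m$ between the walls
and a small quantum number $n$ along them \cite{Bai,OH}. The number of these
bouncing-ball modes below energy $E$ is expected to grow like
$\Nbb(E)\sim E^\delta$.

Semiclassical and adiabatic arguments give $\delta=3/4$ for the stadium
\cite{Tan,BSS} and the upper estimate $9/10$ for the cosine billiard \cite{BSS}.
L\"ock, B\"acker, and Ketzmerick \cite{LBK} related $\delta$ to the rate
$\gamma_{mn}$ at which a mode decays into the chaotic sea. For the cosine billiard
a random-wave model led them to $\gamma_{mn}\propto n^2/\sqrt m$ and to
$\delta=5/8$. The same scaling of the rates appears in the diffraction theory of
open resonators and of polygons \cite{Wei,BS}. For the stadium their numerically
evaluated prediction fell roughly like $1/m$, in support of $\delta=3/4$. None
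of these exponents has been proved.

The rigorous results are much weaker. Hassell \cite{Has} showed that almost every
stadium has a sequence of eigenfunctions which is not equidistributed in phase
space. This was recently extended to position space \cite{LL,Han}. Closest to
the present work is that of Li and Zworski \cite{LZ}. For almost every horizontal
stretching of the stadium they obtain quasimodes with vanishing error, for $n=1$
and some sequence of $m$, and eigenfunctions concentrating on the rectangle. Their
argument gives no rate of convergence, and they point out that it does not show an
eigenfunction to be close to a rectangle mode. To our knowledge no power-law
lower bound on $\Nbb(E)$ has been proved for any of these billiards.

Here we prove three statements for a class of stretched billiards which contains
the cosine, the stadium, and the Sinai billiard.
\begin{itemize}
\item The averaged decay rate lies between two constant multiples of
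$n^2/\sqrt m$ (Theorem~\ref{th:rate}). Applied to this rate, the criterion of
Ref.~\cite{LBK} gives $5/8$ instead of $3/4$ for the stadium.
\item Outside a set of stretchings of measure $O(n\,m^{-1/4})$, one eigenfunction
is close in norm to the rectangle mode $(m,n)$ (Theorem~\ref{th:mode}). Sequences
of such eigenfunctions exist outside a set of Hausdorff dimension at most $8/9$.
\item For almost every stretching, $\Nbb(E)\geq E^{5/8}/\ln^2E$ at large $E$. The
exponent is exact for the modes with $n\ll\sqrt m$ whose eigenvalues stay near
those of the rectangle (Theorem~\ref{th:count}).
\end{itemize}
From Ref.~\cite{LZ} we take a source on the edge of the rectangle, the
continuation to complex stretching, and the return to real stretching by harmonic
measure. Following eigenvalues under a change of shape is Hassell's idea
\cite{Has}. The new ingredients are a sharp estimate in the wing, a proof that
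the wing must radiate, and a bound on near-degeneracies below the mean level
spacing. Since we vary the stretching, our results do not decide any single
prescribed billiard, such as the stadium with exactly circular ends.

The decay rates are treated in Sec.~\ref{sec:coupling}. In Sec.~\ref{sec:count}
we construct the eigenfunctions and count them. Section~\ref{sec:sum} collects the
results and the questions left open.

\section{Coupling to the chaotic modes}
\label{sec:coupling}

\subsection{Stretched billiards and the chaotic subspace}

Let $\Omega=\{-\pi<x<b,\ 0<y<h(x)\}$, where $h$ is continuous on $[-\pi,b]$ and
$h=\pi$ for $x\leq0$. The part $x<0$ is the rectangle $R$ and the part $x>0$ is
the wing $W$. On $(0,b)$ let $h$ be positive and $C^2$. With $\kappa=-h'$ and
$d(x)=\min(x,b-x)$ we assume there
\begin{equation}\label{eq:shape}
 \kappa\geq c\,d,\qquad |\kappa'|\leq C\kappa/d,\qquad \kappa+h\geq c .
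\end{equation}
Examples follow in Sec.~\ref{sec:appl}. Nothing is assumed about the classical
dynamics, and ``chaotic'' serves only as a name.

The billiard obtained by stretching $\Omega$ horizontally by $s^{-1/2}$ is
unitarily equivalent to $H_s=-s\partial_x^2-\partial_y^2$ with form domain
$H^1_0(\Omega)$. With $e_j(y)=\sqrt{2/\pi}\,\sin j(\pi-y)$, the rectangle modes
and their energies are
\begin{equation}
 \psi_{mn}=\sqrt{2/\pi}\,\sin(nx)\,e_m(y)\,1_R,\qquad E_{mn}=m^2+sn^2 .
\end{equation}
We fix an interval $I=[s_-,s_+]$ with $0<s_-<s_+$. Positive constants $c,C$ depend
only on $h$ and $I$ and may change from line to line. We put $\ell=m^{-1/2}$ and,
unless stated otherwise, assume
\begin{equation}\label{eq:range}
 1\leq n^2\leq c_0m
\end{equation}
with a sufficiently small constant $c_0$. In particular $m$ is large. Norms are
$L^2$ norms, functions are extended by zero outside $\Omega$, and
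$v^{(j)}(x)=\int_0^\pi v\,e_j\ud y$.

For fixed $m$ the regular subspace consists of all functions $a(x)e_m(y)1_R$. Let
$Q$ project onto its orthogonal complement, the chaotic subspace, and let
$\cV=QH^1_0(\Omega)$. For $v\in\cV$ the derivatives $v_x,v_y$ are taken separately
in $R$ and $W$. The component $v^{(m)}$ jumps at $x=0$ from zero to a value
$\tau(v)$. Integrating $\partial_x|v^{(m)}|^2$ over $x>0$ gives
\begin{equation}\label{eq:trace}
 |\tau(v)|^2\leq2\|v\|\,\|v_x\| .
\end{equation}
The space $H^1_0(\Omega)$ consists of the sums $a\,e_m1_R+v$ with $v\in\cV$,
$a\in H^1$, $a(-\pi)=0$, and $a(0)=\tau(v)$. The energies of the two parts add.

The closed form $s\|v_x\|^2+\|v_y\|^2$ on $\cV$ defines an operator $\Hch$ with
eigenvalues $\cE_j$ and real orthonormal eigenfunctions $\phi_j$. Since
$\ker\tau\subset H^1_0(\Omega)$, the min-max principle shows that it has at most
$1+CE$ eigenvalues below $E$. Its response $u\in\cV$ to a source at $x=0$ is
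defined by
\begin{equation}\label{eq:source}
 \int\left(s\,u_xv_x+u_yv_y-E\,uv\right)=\tau(v)\qquad\text{for all }v\in\cV .
\end{equation}
We write $F(s,E)=\tau(u)$. For real $s$,
\begin{equation}\label{eq:F}
 F(s,E)=\sum_j\frac{\tau(\phi_j)^2}{\cE_j-E},\qquad
 \|u\|^2=\sum_j\frac{\tau(\phi_j)^2}{|\cE_j-E|^2}.
\end{equation}

An eigenfunction of $H_s$ with eigenvalue $E=m^2+s\xi^2$, $\xi>0$, has
$a=A\sin\xi(x+\pi)$. Integration by parts shows that its chaotic part satisfies
Eq.~\eqref{eq:source} with the right-hand side multiplied by $-sa'(0)$. If $A=0$,
it is an eigenfunction of $\Hch$. For $\cos\pi\xi\neq0$ the eigenfunctions with
$A\neq0$ are exactly the multiples of
\begin{equation}\label{eq:secular}
 \Psi=\sin\xi(x+\pi)\,e_m1_R-s\xi\cos(\pi\xi)\,u
 \qquad\text{with}\qquad \tan\pi\xi=-s\xi\,\tau(u),
\end{equation}
where $u$ solves Eq.~\eqref{eq:source}.

We define the coupling matrix elements by the boundary integral of
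Ref.~\cite{LBK}, with the exact states $\phi_j$ in place of random waves,
\begin{equation}
 V_j=s\int_0^\pi\phi_j(0^+,y)\,\partial_x\psi_{mn}(0^-,y)\ud y
 =\sqrt{2/\pi}\,sn\,\tau(\phi_j).
\end{equation}
To lowest order in $\xi-n$, Eq.~\eqref{eq:secular} reads
$E-E_{mn}=\sum_jV_j^2/(E-\cE_j)$. Thus the $V_j$ govern the avoided crossings for
every shape of the wing. Fermi's golden rule, with a Lorentzian energy window of
width $\eta$ and averaged over $I$, defines the decay rate
\begin{equation}\label{eq:gamma}
 \bar\gamma_{mn}=\frac1{|I|}\int_I\sum_j
 \frac{2\eta\,V_j^2}{(\cE_j-E_{mn})^2+\eta^2}\ud s
 =\frac{4n^2}{\pi|I|}\int_Is^2\,\im F(s,E_{mn}+i\eta)\ud s .
\end{equation}

\subsection{Suppression of vertical motion}

A chaotic state with energy near $m^2$ cannot move almost vertically. Its
horizontal momentum is at least of order $\sqrt m$. We need this fact in a form
which also covers superpositions of states belonging to different $s$. Let
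$L=\partial_y^2+m^2$.

\begin{lemma}\label{le:wing}
Let $v\in\cV$ satisfy $Lv=\partial_xg+f$ in $R$ and in $W$, with $f,g\in L^2$.
Put $M_\rho=\|v_x\|+\|g\|+\rho\|f\|$.

(a) $\|v\|\leq C\ell M_\ell$.

(b) For each $0<\rho\leq\ell$ there are at most $C/(m\rho^3)$ linear functionals on
$\cV$ whose vanishing at $v$ implies $\|v\|\leq C\rho M_\rho$.
\end{lemma}

\pf Divide each of $(-\pi,0)$ and $(0,b)$ into equal intervals $J$ of length
between $\rho$ and $2\rho$. Let $\|\cdot\|_J$ and $M_J$ denote the norm and
$M_\rho$ on the cell above $J$. Let $h_J$ be the height at the right end of $J$.
Choose $\chi\in C_c^\infty(J)$ with $\int\chi=1$ and $|\chi|+\rho|\chi'|\leq C/\rho$,
and put $\hat v(y)=\int\chi v\ud x$. For $y>h_J$ the function $v$ vanishes at the
right end of $J$. Poincar\'e's inequality on horizontal lines therefore gives
\begin{equation}\label{eq:cell}
 \|v\|_J\leq C\rho M_J+C\rho^{1/2}\|\hat v\|_{L^2(0,h_J)} .
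\end{equation}
On $(0,h_J)$ we have
\begin{equation}\label{eq:ode}
 L\hat v=r:=\int(\chi f-\chi'g)\ud x,\qquad \hat v(0)=0,\qquad
 \|r\|\leq C\rho^{-3/2}M_J .
\end{equation}

For (b), require in each cell that $\hat v(h_J)=0$, and that $\hat v$ is
orthogonal to the Dirichlet modes of $(0,h_J)$ with eigenvalue within $\rho^{-2}$
of $m^2$. Their wave numbers are at least $1$ apart and lie within $1/(m\rho^2)$ of
$m$. So we impose at most $4/(m\rho^2)$ conditions in each of at most $C/\rho$
cells. They imply $\|\hat v\|\leq\rho^2\|r\|$. Inserting this in
Eq.~\eqref{eq:cell} and summing the squares proves (b).

For (a), take $\rho=\Lambda\ell$ with a large constant $\Lambda$. The constants
below do not depend on $\Lambda$. We show that $\|v\|_J\leq C\rho M_J$ in every cell
except the two end cells of the wing. In $R$, the function $\hat v$ vanishes at
$0$ and $\pi$ and is orthogonal to $e_m$. Hence $\|\hat v\|\leq\|r\|/m$, which
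suffices. In $W$, variation of constants in Eq.~\eqref{eq:ode} gives
\begin{equation}\label{eq:cellW}
 \|v\|_J\leq C\rho M_J+C\rho^{1/2}m^{-1}|\hat v'(0)| .
\end{equation}

Let $J$ be an inner interval of the wing and $\kappa_0$ the value of $\kappa$ at
its right end. By Eq.~\eqref{eq:shape}, $\kappa$ is comparable to $\kappa_0$ within
distance $\rho/2$ of $J$. Hence $\kappa_0\geq c\rho$ and
$c\kappa_0\rho\leq h_J\leq\pi$. Put $t_0=\max(\kappa_0^2,\kappa_0^{-2})/m$.
If $\kappa_0\geq1$, then $t_0/h_J\leq C\kappa_0/(m\rho)\leq C\Lambda^{-2}$.
If $\kappa_0<1$, then $h_J\geq c$ or $\kappa_0\geq c$, and in either case again
$t_0/h_J\leq C\Lambda^{-2}$. So $t_0<h_J$ for large $\Lambda$.

Fix a smooth $\omega$ with $\omega(0)=1$ and $\omega=0$ on $[1,\infty)$, and define
\begin{equation}
 \beta(t)=\begin{cases}e^{2imt}\,\omega(t/t_0),&\kappa_0<1,\\
 \omega(t/t_0),&\kappa_0\geq1,\end{cases}
 \qquad \sigma=\beta'-2im\beta .
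\end{equation}
In both cases
\begin{equation}\label{eq:beta}
 \int_0^\infty|\beta'|^2\ud t\leq Cm\kappa_0^{-2},\qquad
 \int_0^\infty|\sigma|^2\ud t\leq Cm\kappa_0^{2}.
\end{equation}
With $t=h(x)-y$ we use the test function $\Phi=\chi(x)e^{imy}[1-\beta(t)]$. It
vanishes on the upper wall, equals $\chi e^{imy}$ near $y=0$, and satisfies
$L\Phi=(\chi/\kappa)e^{imy}\partial_x[\sigma(t)]$. Test the equation for $v$ with
$\Phi\min(1,y/\alpha)$, let $\alpha\to0$, and integrate by parts. The result is
\begin{equation}
 \hat v'(0)=\int\left(vL\Phi+g\Phi_x-f\Phi\right)
 =\int\left[-e^{imy}\sigma(t)\,\partial_x(\chi v/\kappa)+g\Phi_x-f\Phi\right].
\end{equation}
Here $\|\Phi\|\leq C\rho^{-1/2}$ and $|(\chi/\kappa)'|\leq C/(\rho^2\kappa_0)$.
Equation~\eqref{eq:beta} gives $\|\Phi_x\|\leq C(m/\rho)^{1/2}$ and
$\|\sigma(t)\|_J\leq C\kappa_0(m\rho)^{1/2}$. Consequently
\begin{equation}
 |\hat v'(0)|\leq C(m/\rho)^{1/2}\left(M_J+\|v\|_J/\rho\right).
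\end{equation}
Equation~\eqref{eq:cellW} becomes $\|v\|_J\leq C\rho M_J+C\Lambda^{-1}\|v\|_J$,
and we fix $\Lambda$ so that the last term can be absorbed.

In the last cell $v$ vanishes at $x=b$, so $\|v\|_J\leq C\rho\|v_x\|_J$. The norm
on the first cell exceeds that on the second by at most $C\rho\|v_x\|$. Summing
the squares proves (a).\eop

\subsection{Decay rates}

\begin{theorem}\label{th:rate}
In the range \eqref{eq:range}, uniformly for $0<\eta\leq1$,
\begin{equation}\label{eq:rate}
 c\,\frac{n^2}{\sqrt m}\leq\bar\gamma_{mn}\leq C\,\frac{n^2}{\sqrt m}.
\end{equation}
\end{theorem}

\subsubsection{Upper bound}

As in Ref.~\cite{LZ} we let $s$ become complex. Put
$\cD=\{s_-/2<\re s<2s_+,\ -1<\im s<0\}$. We let the energy move with $s$,
$E=m^2+sn^2+z$, where $|z|\leq1$ and $\im z\geq0$, and write $F_z(s)=F(s,E)$.

Let $s$ lie in the closure of $\cD$. Any solution of Eq.~\eqref{eq:source}, or of
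its homogeneous version, satisfies $Lu=-su_{xx}-(sn^2+z)u$ in $R$ and in $W$.
Lemma~\ref{le:wing}(a) gives $\|u\|\leq C\ell\|u_x\|+Cc_0\|u\|$. For small $c_0$
it follows that
\begin{equation}\label{eq:fast}
 \|u\|\leq C\ell\|u_x\|,\qquad n^2\|u\|^2\leq\tfrac12\|u_x\|^2 .
\end{equation}
Taking for $v$ the complex conjugate of $u$ in Eq.~\eqref{eq:source} yields
\begin{equation}\label{eq:pos}
 \im F_z=|\im s|\left(\|u_x\|^2-n^2\|u\|^2\right)+\im z\,\|u\|^2
 \geq\tfrac12|\im s|\,\|u_x\|^2 .
\end{equation}
The same calculation excludes homogeneous solutions for $s\in\cD$. For $\re s>0$
the form in Eq.~\eqref{eq:source} is coercive up to a compact term. By the analytic
Fredholm theorem, $u$ and $F_z$ are therefore analytic in $\cD$ and meromorphic
across the real axis. Equations~\eqref{eq:trace}, \eqref{eq:fast}, and
\eqref{eq:pos} give $|F_z|^2\leq C\ell\|u_x\|^2\leq C\ell|F_z|/|\im s|$, that is,
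\begin{equation}\label{eq:Fbound}
 |F_z(s)|\leq C\ell/|\im s|,\qquad s\in\cD .
\end{equation}

Fix $s_0\in\cD$ and map $\cD$ conformally onto a disk with center $s_0$. A
nonnegative harmonic function $P$ is then the Poisson integral of a positive
measure of mass $P(s_0)$ \cite{Gar}. If $P$ is continuous up to the real axis, this
measure is comparable to $P(s)\ud s$ on $I$. Hence
\begin{equation}\label{eq:poisson}
 \int_IP\ud s\leq CP(s_0).
\end{equation}
The choice $P=\im F_{i\eta}$ proves the upper bound in Eq.~\eqref{eq:rate}.

For later use, let $G$ be analytic in $\cD$ with $\im G\geq0$, and meromorphic
across the real axis. For $\lambda>0$ the function $P=\re[G/(G+i\lambda)]$ lies
between $0$ and $|G|/\lambda$, and $P\geq1/2$ where $|G|\geq\lambda$.
Equation~\eqref{eq:poisson} gives the Kolmogorov-type inequality
\begin{equation}\label{eq:weak}
 \left|\{s\in I:|G(s)|\geq\lambda\}\right|\leq C|G(s_0)|/\lambda .
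\end{equation}

\subsubsection{Lower bound}

The wing stops the mode within a distance of order $\ell$, and there it touches the
wave only near $y=\pi$. We show that this cannot happen without radiation into
the channels $e_{m-k}$, $k\geq1$.

It suffices to treat large $m$, since $c_0$ may afterwards be decreased. Suppose
that $\bar\gamma_{mn}\sqrt m/n^2\to0$ along a sequence $(m,n,\eta)$ with
$m\to\infty$ and $n^2/m\to\nu\geq0$. For $z=i\eta$ and $s\in\cD$ put
\begin{equation}
 U_k(X)=\ell^{-1}u^{(m-k)}(\ell X),\qquad k=0,1,2,\dots
\end{equation}
By Eqs.~\eqref{eq:fast}--\eqref{eq:Fbound}, $\|u_x\|=O(\ell^{1/2})$ and
$\|u\|=O(\ell^{3/2})$, locally uniformly in $\cD$. So $U_0$ is bounded in
$H^1(0,\infty)$, and $U_k$ is bounded in $H^1(\mathbb R)$ for $k\geq1$. By Montel's
theorem we may assume that $\ell^{-1}\im F_{i\eta}(s)\to P(s)$ and
$U_k(0)\to a_k(s)$ for all $k\geq1$, with $P$ harmonic and $a_k$ analytic. The
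measures representing $\ell^{-1}\im F_{i\eta}$ have bounded mass, and by assumption
their mass on $I$ tends to zero. Hence $P(s)\to0$ as $s$ approaches any interior
point of $I$.

Now fix $s\in\cD$ and pass to weak limits, again denoted by $U_k$. Define $p_k$ by
$p_k^2=-\nu-2k/s$ and $\re p_k>0$. We claim that, for $k\geq1$ and
$\varphi\in H^1(\mathbb R)$,
\begin{equation}\label{eq:limit}
 s\int_{\mathbb R}\left(U_k'\varphi'+p_k^2U_k\varphi\right)\ud X
 =s\int_0^\infty\left(U_0'\varphi'-\nu U_0\varphi\right)\ud X-\varphi(0).
\end{equation}
By density we may take $\varphi\in C_c^\infty$. With $t=\pi-y$, the function
$w=e_{m-k}-e_m$ obeys $|w|\leq kt$, $|w'|\leq k(1+mt)$, and
$Lw=(2km-k^2)e_{m-k}$. Let $\theta(t/\alpha)$ be a smooth cutoff which vanishes for
$t\leq\alpha$ and equals $1$ for $t\geq2\alpha$. For $m\alpha\geq1$ we have, in
$L^2(0,\pi)$,
\begin{equation}
 \|(1-\theta)w\|+m^{-1}\|L[(1-\theta)w]\|\leq Ck\sqrt\alpha .
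\end{equation}
For large $m$ the function $\varphi(x/\ell)\theta w$ lies in $H^1_0(\Omega)$.
Insert its projection by $Q$ into Eq.~\eqref{eq:source} and integrate by parts in
$y$. Replacing $\theta w$ by $w$ changes each term by $O(\sqrt\alpha)$, by the
bounds on $\|u\|$ and $\|u_x\|$. Letting $m\to\infty$ and then $\alpha\to0$ gives
Eq.~\eqref{eq:limit}.

For $X<0$, Eq.~\eqref{eq:limit} implies $U_k=a_k(s)e^{p_kX}$. Since
$\re p_k\leq C_k|\im s|$, Eq.~\eqref{eq:pos} yields
\begin{equation}
 P(s)\geq\tfrac12|\im s|\int_{-\infty}^0|U_k'|^2\ud X
 =\frac{|\im s|\,|p_k|^2}{4\re p_k}\,|a_k(s)|^2\geq c_k|a_k(s)|^2 ,
\end{equation}
with $c_k>0$ independent of $s$. So $a_k$ tends to zero on the interior of $I$. By
Schwarz reflection it vanishes throughout $\cD$.

Thus $U_k=0$ on $X\leq0$ for all $k\geq1$. Let $Z(p)$ be the right-hand side of
Eq.~\eqref{eq:limit} for $\varphi=e^{-p|X|}$. For $p=p_k$ the left-hand side
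vanishes after an integration by parts, so $Z(p_k)=0$. The function $Z(p)/p$ is
bounded and analytic for $\re p>1$. Unless it vanishes identically, its zeros
there obey the Blaschke condition $\sum(\re p-1)/|p|^2<\infty$ \cite{Gar}. But
$s$ is not real, so both $\re p_k$ and $|p_k|$ grow like $\sqrt k$, and this sum
diverges. Hence $Z\equiv0$, which means
\begin{equation}
 \int_0^\infty U_0\,e^{-pX}\ud X=\frac{p\,U_0(0)-1/s}{p^2+\nu}.
\end{equation}
Then $U_0$ solves $U_0''+\nu U_0=0$ with $U_0'(0)=-1/s$. This contradicts
$U_0\in L^2(0,\infty)$ and completes the proof of Theorem~\ref{th:rate}.\eop

\subsection{Examples}
\label{sec:appl}

The desymmetrized cosine, stadium, and Sinai billiards have the wings
\begin{equation}
 h=\arccos(2x/b-1),\qquad h=\pi\sqrt{1-x^2/b^2},\qquad
 h=\pi-r_0\sqrt{1-(1-x/b)^2},
\end{equation}
with $0<r_0<\pi$. Up to factors which are smooth and positive on $[0,b]$, their
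slopes $\kappa$ are $x^{-1/2}(b-x)^{-1/2}$, $x(b-x)^{-1/2}$, and $x^{-1/2}(b-x)$.
All three satisfy Eq.~\eqref{eq:shape}, and so does a straight slanted wall. A
stretched cosine billiard is again a cosine billiard. The stadium has circular
ends at $s=b^2/\pi^2$ and elliptical ends otherwise, and it is ergodic for an open
set of parameters \cite{MKC}.

For the cosine billiard, Theorem~\ref{th:rate} proves the scaling predicted in
Ref.~\cite{LBK}. For the stadium it excludes an asymptotic decrease like $1/m$
once the rate is averaged over any fixed interval of stretchings, however short.
It does not determine the prefactor, or the value of $m$ at which the asymptotic
behavior sets in.

\section{Counting the bouncing-ball modes}
\label{sec:count}

\subsection{Near-degeneracies with chaotic levels}

Even a weakly coupled mode mixes with a chaotic level that lies very close to it.
The following estimate, of the type introduced by Wegner \cite{Weg}, shows that
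this is rare.

\begin{lemma}\label{le:wegner}
For $0<\eta\leq1$, the set of $s\in I$ for which $\Hch$ has an eigenvalue within
$\eta$ of $E_{mn}$ is a union of at most $Cm^2$ intervals of total length at most
$C\eta$.
\end{lemma}

\pf The $\cE_j$ and $\phi_j$ can be chosen analytic in $s$
\cite[Chap.~VII]{Kat}. Differentiating the eigenvalue equation gives
\begin{equation}\label{eq:HF}
 \int\partial_x\phi_i\,\partial_x\phi_j=\cE_j'\,\delta_{ij}
 \qquad\text{whenever }\cE_i=\cE_j .
\end{equation}
Put $B(v,\tilde v)=\int(v_x\tilde v_x-n^2v\tilde v)$. Inside the window the
derivative of $\cE_j-E_{mn}$ is $B(\phi_j,\phi_j)$, which is positive by
Eq.~\eqref{eq:fast}. So each branch passes through the window at most once. Such a
branch has $\cE_j(s_-)\leq Cm^2$, and hence there are at most $Cm^2$ of them.

For real $|z|\leq\eta$ consider the branches with $\cE_j-E_{mn}=z$ at some
$s_j\in I$. Let $q_j$ be $\phi_j(s_j)$, rescaled so that $B(q_j,q_j)=1$. Changing
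variables from $s$ to $z$, the total length is at most
\begin{equation}\label{eq:length}
 \int_{-\eta}^{\eta}\sum_j\|q_j\|^2\ud z .
\end{equation}
The eigenvalue equations give $(s_i-s_j)B(q_i,q_j)=0$. Together with
Eq.~\eqref{eq:HF} this shows $B(q_i,q_j)=\delta_{ij}$.

For a real vector $\mathbf a=(a_j)$ put $v=T\mathbf a=\sum a_jq_j$ and
$\tilde v=\sum s_ja_jq_j$. Then
\begin{equation}
 Lv=-\tilde v_{xx}-n^2\tilde v-zv,\qquad \|v_x\|^2=|\mathbf a|^2+n^2\|v\|^2 ,
\end{equation}
and the second identity also holds for $\tilde v$ with $(s_ja_j)$ in place of
$\mathbf a$. So Lemma~\ref{le:wing} applies with
$M_\rho\leq C(1+n\|T\|)|\mathbf a|$ for all $\rho\leq\ell$. Part (a) gives
$\|T\|\leq C\ell+C\sqrt{c_0}\,\|T\|$. Hence $\|T\|\leq C\ell$ and
$M_\rho\leq C|\mathbf a|$.

By part (b) and the min-max principle, the $k$th largest singular value of $T$ is
at most $C\rho$ if $k>C/(m\rho^3)$ and $\rho\leq\ell$. It is therefore at most
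$C(mk)^{-1/3}$ for $k\geq C\sqrt m$. For smaller $k$ the same bound follows from
$\|T\|\leq C\ell$. The sum in Eq.~\eqref{eq:length} is the sum of the squared
singular values, so it is at most $C\sum_{k\leq Cm^2}(mk)^{-2/3}\leq C$.\eop

\subsection{Individual modes}

\begin{theorem}\label{th:mode}
(a) Let $m,n\geq1$ be arbitrary and $0<\varepsilon\leq1$. For all $s\in I$ outside
at most $Cm^2$ intervals of total length at most $Cn\,m^{-1/4}/\varepsilon$, the
operator $H_s$ has a simple eigenvalue $E$ with a normalized eigenfunction $\psi$
such that
\begin{equation}\label{eq:close}
 \|\psi-\psi_{mn}\|\leq\varepsilon,\qquad |E-E_{mn}|\leq\varepsilon .
\end{equation}

(b) Assume Eq.~\eqref{eq:range} and fix $\Delta>0$. The set of $s\in I$ for which
$H_s$ has a normalized eigenfunction with $|\langle\psi|\psi_{mn}\rangle|^2>1/2$
and $|E-E_{mn}|\leq\Delta$ has measure at most $C_\Delta\sqrt m/n^2$.
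\end{theorem}

\pf (a) Put $\eta=n\,m^{-1/4}/\varepsilon$. We may assume that $\eta$ is below a
small constant, since otherwise all of $I$ can be removed. Then
Eq.~\eqref{eq:range} holds. Put $\lambda=c_1\varepsilon^2\eta/n^2$ with a small
constant $c_1$. Remove the $s$ for which $\Hch$ has an eigenvalue within $2\eta$ of
$E_{mn}$, and those for which $|F_{\eta}(s)|$ or $|F_{-\eta}(s)|$ exceeds
$\lambda$. By Lemma~\ref{le:wegner} and Eqs.~\eqref{eq:Fbound} and \eqref{eq:weak},
the removed set has measure at most $C\eta+C\ell/\lambda\leq C\eta/c_1$. The
functions $F_{\pm\eta}$ are real on $I$ and have at most $Cm^2$ poles there. By
Eq.~\eqref{eq:pos} they are monotone between the poles. So at most $Cm^2$ intervals
are removed.

Fix a remaining $s$ and let $|E-E_{mn}|\leq\eta$. By Eq.~\eqref{eq:F}, $F$
increases on this window, so $|F|\leq\lambda$. Its derivative
$\partial_EF=\|u\|^2$ varies there by at most a factor of $9$, so
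$\|u\|^2\leq9\lambda/\eta$. On the window $|\xi-n|\leq1/4$ and
$|s\xi F|\leq Cc_1\eta/n$. At its two ends $\tan\pi\xi$ has opposite signs and
modulus at least $c\eta/n$. For small $c_1$ the condition in
Eq.~\eqref{eq:secular} therefore has a solution, and for this solution
\begin{equation}
 |\xi-n|\leq Cn\lambda,\qquad |E-E_{mn}|\leq Cn^2\lambda,\qquad
 \|s\xi u\|^2\leq Cn^2\lambda/\eta=Cc_1\varepsilon^2 .
\end{equation}
Normalizing $(-1)^n\Psi$ gives Eq.~\eqref{eq:close} if $c_1$ is small enough. The
eigenvalue is simple because it is not an eigenvalue of $\Hch$.

(b) Constants may now depend on $\Delta$. The claim is trivial for bounded $n$, so
we may assume $|\xi-n|\leq C/n\leq1/4$. The overlap condition forces $\psi=A\Psi$
with $|A|\geq c$. Equation~\eqref{eq:secular} then gives $\|u\|\leq C/n$ and
$|\tau(u)|\leq C/n^2$. Let $\tilde u$ solve Eq.~\eqref{eq:source} at
$\tilde E=E_{mn}+i$. Subtracting the two equations, and testing each with the other
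solution, we find
\begin{equation}
 \tilde u=u+(\tilde E-E)(\Hch-\tilde E)^{-1}u,\qquad
 \tau(\tilde u)=\tau(u)+(\tilde E-E)\int u\tilde u .
\end{equation}
Hence $\|\tilde u\|\leq C/n$ and $|F_i(s)|\leq C/n^2$. On the other hand,
Theorem~\ref{th:rate} with $\eta=1$ and Eq.~\eqref{eq:poisson} give
$|F_i(s_0)|\geq c\ell$. Equation~\eqref{eq:weak} with $G=-1/F_i$ proves the
claim.\eop

Part (a) also bounds the size of the exceptional set. For fixed $n$ and
$\varepsilon$, the $s\in I$ at which Eq.~\eqref{eq:close} fails for all $m\geq m_0$
are covered by the intervals $J$ removed for any one such $m$. For $0<D<1$,
H\"older's inequality gives $\sum|J|^D=O(m^{2(1-D)-D/4})$, which tends to zero if
$D>8/9$. We take the countable union over $n$, $m_0$, rational $\varepsilon$, and
intervals $I$ exhausting $(0,\infty)$. \emph{Outside a set of $s$ of Hausdorff
dimension at most $8/9$, there is for every $n$ a sequence $m\to\infty$ with
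eigenfunctions satisfying $\|\psi-\psi_{mn}\|\to0$.}

\subsection{Counting by overlap}

We use the overlap threshold $1/2$ of Ref.~\cite{LBK}. Let $\Nbb(E)$ be the number
of pairs $(m,n)$, $n\leq m$, for which $H_s$ has a normalized eigenfunction
$\psi_l$ with $E_l\leq E$ and $|\langle\psi_l|\psi_{mn}\rangle|^2>1/2$. No
eigenfunction can serve two pairs. Let $\Nbb^\Delta(E)\leq\Nbb(E)$ count the pairs
which also satisfy Eq.~\eqref{eq:range} and $|E_l-E_{mn}|\leq\Delta$. Here $\Delta$
is any fixed tolerance, for instance the mean level spacing, and the constants may
depend on it.

\begin{theorem}\label{th:count}
For large $E$,
\begin{equation}\label{eq:mean}
 cE^{5/8}\leq\int_I\Nbb^\Delta(E)\ud s\leq CE^{5/8}.
\end{equation}
For almost every $s\in I$ and all $E$ above a threshold depending on $s$,
\begin{equation}\label{eq:ae}
 \frac{E^{5/8}}{\ln^2E}\leq\Nbb^\Delta(E)\leq E^{5/8}\ln^2E .
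\end{equation}
Both lower bounds hold for $\Nbb(E)$ as well.
\end{theorem}

\pf Let $E^{-1/8}\leq\vartheta\leq1$ and consider the pairs with
$\sqrt E/4\leq m\leq\sqrt E/2$ and $n\leq\vartheta E^{1/8}$. There are at least
$c\vartheta E^{5/8}$ of them. By Theorem~\ref{th:mode}(a) with
$\varepsilon=\min(1/2,\Delta)$, each is counted in $\Nbb^\Delta(E)$, with
$\langle\psi|\psi_{mn}\rangle\geq7/8$, except on a set of measure at most
$C\vartheta$. By Markov's inequality, more than half of them fail only on a set of
at most twice that measure. Thus
\begin{equation}\label{eq:prob}
 \left|\{s\in I:\Nbb^\Delta(E)<c\vartheta E^{5/8}\}\right|\leq C\vartheta .
\end{equation}
A small fixed $\vartheta$ gives the lower bound in Eq.~\eqref{eq:mean}. The upper
bound follows from Theorem~\ref{th:mode}(b),
\begin{equation}
 \int_I\Nbb^\Delta(E)\ud s\leq C\sum_{m^2\leq E+\Delta}\ \sum_{n\geq1}
 \min\left(1,\frac{\sqrt m}{n^2}\right)
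 \leq C\sum_{m^2\leq E+\Delta}m^{1/4}\leq CE^{5/8}.
\end{equation}
Finally take $E=2^k$ and $\vartheta=k^{-3/2}$. The sets on which $\Nbb^\Delta(E)$
lies outside $[c\vartheta E^{5/8},E^{5/8}/\vartheta]$ have summable measures. The
Borel--Cantelli lemma and monotonicity in $E$ give Eq.~\eqref{eq:ae}.\eop

In Ref.~\cite{LBK} the overlap is taken with adiabatic modes. This does not affect
the lower bounds. The horizontal factor $a(x)$ of an adiabatic mode is the $n$th
eigenfunction of $-s\partial_x^2+m^2(\pi^2/h^2-1)$, and its eigenvalue $s\xi^2$ is
at most $sn^2$. In the wing the potential exceeds $cm^2x^2$. By scaling, the energy
stored there is at least $cm\int_0^b|a|^2+c\sqrt m\,|a(0)|^2$. So the norm of $a$ in
the wing is $O(n\ell)$, and min-max comparison with the Robin problem on
$(-\pi,0)$ gives $\xi=n+O(n\ell)$. Up to a sign, the adiabatic mode thus differs
from $\psi_{mn}$ by $O(n\ell)$. This tends to zero for the pairs used in
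Eq.~\eqref{eq:prob}.

\subsection{Counting by decay rates}

The second criterion of Ref.~\cite{LBK} accepts a mode if its typical coupling is
less than half the mean level spacing. This amounts to $\gamma_{mn}<\Gamma$ with a
constant $\Gamma$. We apply it to the rates \eqref{eq:gamma} in the range
\eqref{eq:range}, which contains of the order of $E^{3/4}$ pairs with
$E_{mn}\leq E$. By Theorem~\ref{th:rate} all pairs with
$n<c\sqrt\Gamma\,m^{1/4}$ are accepted, and all pairs with
$n>C\sqrt\Gamma\,m^{1/4}$ are rejected. For large $E$ the number
$\Nbb^\gamma(E)$ of accepted pairs therefore satisfies
\begin{equation}
 c\sqrt\Gamma\,E^{5/8}\leq\Nbb^\gamma(E)\leq C\sqrt\Gamma\,E^{5/8}.
\end{equation}
This holds for the stadium as for the cosine billiard. Only a fraction of order
$E^{-1/8}$ of these $E^{3/4}$ candidates is weakly coupled.

\section{Summary}
\label{sec:sum}

For every wing obeying Eq.~\eqref{eq:shape}, the decay rate of a bouncing-ball
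mode with $n\ll\sqrt m$, averaged over the stretching, has the exact order
$n^2/\sqrt m$. Whether the wing begins with a corner or with a jump of curvature
affects only the constants. For $n\ll m^{1/4}$ and most stretchings, the rectangle
mode is close to a single eigenfunction. This proves $\Nbb(E)\geq E^{5/8-o(1)}$ for
almost every stretching of the cosine, the stadium, and the Sinai billiard. In
the range \eqref{eq:range} the exponent $5/8$ is exact, both for the count by
decay rates and for the count by overlap and eigenvalue together.

Two questions remain open. First, we have no matching upper bound for the count by
overlap alone. It would require control of modes with strongly shifted eigenvalues
and of modes outside the range \eqref{eq:range}. With that definition $\delta=3/4$
is not excluded for the stadium, although the averaged decay rates do not support
it. Second, the method stretches the wing together with the rectangle, so it does
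not reach the family of stadiums with circular ends.

\end{document}
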